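\documentclass[reqno]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ass}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\I}{\mathcal I}
\newcommand{\E}{\mathcal E}
\newcommand{\vv}{\mathsf v}
\newcommand{\nn}{\mathbf n}
\newcommand{\g}{\mathfrak g}
\newcommand{\bb}{\mathfrak b}

\title[Critical well-posedness for the ZK equation]{Well-posedness and scattering for the Zakharov-Kuznetsov equation at the critical regularity in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
For every $d\ge3$ we prove that the Zakharov-Kuznetsov equation is locally well-posed in the scaling critical space $H^{(d-4)/2}(\R^d)$, and that small data in $\dot H^{(d-4)/2}(\R^d)$ lead to global solutions which scatter. In particular, small data scattering holds in $\dot H^{-1/2}(\R^3)$, $L^2(\R^4)$ and $H^{1/2}(\R^5)$, without symmetry assumptions.
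\end{abstract}
\maketitle

\section{Introduction}
We study the Cauchy problem
\begin{equation}\label{ZK}
\partial_tu+\partial_x\Delta u=\partial_x(u^2),\qquad u(0)=u_0,
\end{equation}
for a real-valued function $u(t,x,y)$, where $(x,y)\in\R\times\R^{d-1}$ and $d\ge3$. Zakharov and Kuznetsov \cite{ZK} proposed this equation for ion-acoustic waves in a magnetized plasma. Its scaling symmetry $u\mapsto\lambda^2u(\lambda^3t,\lambda x,\lambda y)$ preserves the norm of $\dot H^{s_c}$, where
\[
s_c=\frac{d-4}2 .
\]
Herr and Kinoshita \cite{HK1} proved local well-posedness in $H^s(\R^d)$ for $s>s_c$. We settle the endpoint in every dimension $d\geq3$.

\begin{thm}\label{main}
Let $d\ge3$. Then \eqref{ZK} is locally well-posed in $H^{s_c}(\R^d)$. That is, every element of $H^{s_c}$ has a neighbourhood $\mathcal U$ and a time $T>0$ such that the solutions with data in $\mathcal U\cap H^\infty$ exist on $[-T,T]$, and the data-to-solution map extends to an analytic and Lipschitz map $\mathcal U\to C([-T,T];H^{s_c})$.
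\end{thm}

Let $U(t)=e^{-t\partial_x\Delta}$. The space $X^{s_c}$ below is defined in Section \ref{sec:pre}.

\begin{thm}\label{scat}
Let $d\ge3$. If $\|u_0\|_{\dot H^{s_c}}$ is sufficiently small, then \eqref{ZK} has a global solution $u\in C(\R;\dot H^{s_c})$. It is unique in a small ball of $X^{s_c}$, it depends Lipschitz continuously on $u_0$, and $U(-t)u(t)$ converges in $\dot H^{s_c}$ as $t\to\pm\infty$. If also $u_0\in L^2$, then $u\in C(\R;L^2)$ and the convergence holds in $L^2$ as well.
\end{thm}

For $d=3$, the nonlinearity is defined as the sum of its Littlewood-Paley pieces, whose Duhamel integrals converge in $X^{s_c}$.

The exponent in Theorem \ref{main} cannot be lowered. If the flow is $C^2$ at the origin of $H^s$, then its second Picard iterate is bounded by $C\|u_0\|_{H^s}^2$. Testing this on rescalings of a fixed function gives $\lambda^{s-s_c}\lesssim\lambda^{2(s-s_c)}$ as $\lambda\to\infty$, so $s\geq s_c$.

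Since $L^{3/2}(\R^3)\subset\dot H^{-1/2}(\R^3)$, Theorem \ref{scat} implies

\begin{cor}
If $d=4$, data which are small in $L^2(\R^4)$ give global solutions which scatter in $L^2$. If $d=3$, the same holds for data in $L^2(\R^3)$ which are small in $L^{3/2}(\R^3)$.
\end{cor}

\subsection*{Previous results}
In dimension two, Kinoshita \cite{Ki} obtained local well-posedness for $s>-1/4$. In dimension three, the results of Linares and Saut \cite{LS}, Ribaud and Vento \cite{RV}, and Molinet and Pilod \cite{MP} were superseded by the subcritical theorem of \cite{HK1}.

The closest earlier work at the critical regularity is \cite{HK2}. There Herr and Kinoshita prove small data scattering in $H^{s_c}$ and $\dot H^{s_c}$ for $d\ge6$, in the smaller Besov space $B^{1/2}_{2,1}$ for $d=5$, and for $d\ge4$ if the data are radial in $y$. Thus Theorem \ref{scat} is new for $d=3,4,5$. For $d=3$, Segata \cite{Se} constructed solutions which scatter to a prescribed free wave.

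Bejenaru, Borges and Chan \cite{BBC} recently proved small data scattering in $\dot H^{-1/2}(\R^3)$ for a quadratic Schr\"odinger equation. They transfer trilinear restriction estimates below $L^1$, from \cite{Be2,BC}, to spaces of bounded variation. The present paper rests on the same principle.

\subsection*{Strategy of proof}
We have to bound $\int u_1u_2u_3$ globally in time and without a logarithmic loss. In place of the nonlinear Loomis-Whitney inequality used in \cite{HK1}, we use a trilinear restriction estimate in $L^{1-\theta}$ which tolerates vanishing curvature (Proposition \ref{restr}). It yields a gain whenever one factor is small in $L^\infty$. It passes to step functions in time by domination with square functions, as in \cite{Ca}. Near the resonances at which transversality fails we use a Whitney decomposition. This goes back to \cite{Ki,HK1}, and the coordinates come from \cite{GH}.

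Two difficulties are specific to $d=3$. First, all Whitney scales contribute equally. We sum them by decomposing the data according to their angular concentration. Second, near certain resonant triples one of the three waves loses its dispersion. There we solve the equation with a component of $y$ as the evolution variable, in the spirit of the lateral spaces of \cite{BIKT}.

\subsection*{Outline of the paper}
Section \ref{sec:pre} contains the function spaces and the estimates for free waves. In Section \ref{sec:key} we state the key bilinear estimate, deduce the main theorems, and reduce it to bounds on boxes. These are proved in Sections \ref{sec:1}--\ref{sec:3}, which treat high modulations, transversal resonances and degenerate resonances. The appendix proves the restriction estimate.

\section{Preliminaries}\label{sec:pre}
\subsection{Notation}
The letters $C$ and $c$ denote large and small positive constants, which may change from line to line. An estimate involving $\e$ and $\theta$ means that for every $\e>0$ it holds for some $\theta>0$, with a constant depending on $\e$. Exponents called $C$ or $c$ do not depend on $\e$. We often combine two upper bounds by taking a weighted geometric mean.

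We write $\zeta=(\xi,\eta)\in\R\times\R^{d-1}$ and $\phi(\zeta)=\xi|\zeta|^2$. For a phase $\psi$ let
\[
E_\psi f(t,x,y)=\int e^{i(t\psi(\zeta)+(x,y)\cdot\zeta)}f(\zeta)\,d\zeta,\qquad E=E_\phi .
\]
We call $f$ the \emph{data} and put $\|f\|=\|f\|_{L^2}$. Data may take values in a Hilbert space. For $N\in2^{\mathbb Z}$, $P_N$ is the smooth Littlewood-Paley projection to $N/2\le|\zeta|\le2N$. Finally, $\I F=\int_0^tU(t-t')F(t')\,dt'$.

\subsection{Step waves and function spaces}
We use linear forms $\ell$ of $Z=(t,x,y)$ as evolution variables. The \emph{temporal} one is $\ell=t$, and we put $D_{N,t}=\{N/4\le|\zeta|\le4N\}$. If $d=3$ we also allow the \emph{lateral} ones $\ell=y\cdot e$, $e\in\{\pm e_1,\pm e_2\}$, with
\[
D_{N,\ell}=\{\zeta\in D_{N,t}:|\xi|\ge N/10,\ \eta\cdot e\ge N/10\}.
\]
A \emph{step wave} is a finite sum $u=\sum_k1_{I_k}(\ell)Ef_k$, where the $I_k$ are disjoint bounded intervals and the $f_k$ are supported in $D_{N,\ell}$. We set
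\[
[u]=\Big(\sum_k\|f_k\|^2\Big)^{1/2},\qquad [u]_\infty=\sup_k\|f_k\|,\qquad Su=\Big(\sum_k|Ef_k|^2\Big)^{1/2}.
\]
Thus $Su$ is the modulus of a free wave with $\ell^2$-valued data of norm $[u]$. We write $u^A$ for the step wave with data $1_Af_k$.

Let $V^q_{N,\ell}$ consist of the functions $u(Z)=E[f(\ell(Z))](Z)$ with spatial Fourier support in $D_{N,\ell}$, where $f:\R\to L^2(D_{N,\ell})$ is continuous and has finite $q$-variation. The norm is $\sup\|f\|$ plus the $q$-variation. By \cite{KT} or \cite[Proposition 2.5]{HHK}, each $u$ in the unit ball has a uniformly convergent decomposition
\begin{equation}\label{steps}
u=\sum_{n\ge0}u^{(n)},\qquad u^{(n)}\text{ has }O(2^{qn})\text{ steps},\qquad [u^{(n)}]_\infty\lesssim2^{-n}.
\end{equation}
The outermost intervals may be unbounded here. We always integrate against a step wave with bounded intervals, so they can be truncated by dominated convergence.

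For some $p<2$ close to $2$, we define
\[
X_N=V^2_{N,t}\cap\sum_\ell V^p_{N,\ell},\qquad \|u\|_{X^s}^2=\sum_NN^{2s}\|P_Nu\|_{X_N}^2 .
\]
For $d\ge4$ this is simply $X_N=V^p_{N,t}$. By \eqref{steps}, each $u\in X_N$ is a sum of step waves $u^{(n)}$ with $\sum[u^{(n)}]\lesssim\|u\|_{X_N}$. If $u\in X^s$, then $U(-t)u(t)$ is continuous in $\dot H^s$ and has limits at $\pm\infty$.

Fix $\chi\ge0$ with $\int\chi=1$ and $\widehat\chi\in C_c^\infty(-1,1)$. Let $u_{\le L}$ be obtained from a step wave $u$ by convolving each $1_{I_k}$ with $L\chi(L\,\cdot)$. Then
\begin{equation}\label{mod}
|u_{\le L}|\le Su,\qquad \|u_{\le L}\|_\infty\le\sup_k\|f_k\|_{L^1},\qquad \|u-u_{\le L}\|_2\lesssim L^{-1/2}[u],
\end{equation}
where $N\sim1$ in the lateral case. The last bound follows from Plancherel's theorem on the hyperplanes $\ell=s$, together with $\int\|f(s)-f(s-s')\|^2ds\lesssim|s'|[u]^2$ for $f=\sum1_{I_k}f_k$. Put
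\[
\Lambda=\int u_1u_2u_3\,dZ,\qquad \Lambda_L=\int (u_1)_{\le L}(u_2)_{\le L}(u_3)_{\le L}\,dZ,\qquad\Lambda_\infty=\Lambda .
\]
The form $\Lambda_L$ vanishes unless the supports of the data contain an \emph{$L$-resonant triple}. By this we mean that $|\sum\phi(\zeta_j)|\le3L$ and $|\sum\zeta_j|\le3L$, with $\sum\zeta_j=0$ if all three waves are temporal.

\subsection{Strichartz type estimates and transversal estimates}
\begin{prop}\label{str}
Let $f,g$ be Hilbert space valued, with norm at most $1$.
\begin{enumerate}
\item[(a)] If $|\zeta|\lesssim1$ on the support of $f$, then $\|Ef\|_4\lesssim1$. If moreover $|\xi|\sim\alpha$ there, then $\|Ef\|_{7/2}\lesssim\alpha^{-C}$.
\item[(b)] If $f$ is supported in a box with sides $\gamma\times\mu\times\dots\times\mu$ on which $|\xi|\sim\alpha$, then $\|Ef\|_4\lesssim(\gamma/\alpha)^{1/4}\mu^{(d-3)/4}$.
\item[(c)] Let $e$ be a unit vector with $|\partial_e\phi(\zeta)-\partial_e\phi(\zeta')|\ge v$ for $\zeta\in\operatorname{supp}f$, $\zeta'\in\operatorname{supp}g$. If the projection of one of the supports along $e$ has measure at most $m$, then $\||Ef||Eg|\|_2\lesssim(m/v)^{1/2}$.
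\end{enumerate}
\end{prop}
\begin{proof}
By Minkowski's inequality it suffices to treat scalar data. The first bound in (a) is \cite[Proposition 2.1]{HK1}. For the second, integrating out $\eta$ in the $TT^*$ kernel leaves
\[
\int\chi_0(\xi/\alpha)(t\xi)^{-(d-1)/2}e^{i(x\xi+t\xi^3-|y|^2/(4t\xi))}d\xi
\]
with a bump function $\chi_0$. The third derivative of the phase is at least $6|t|$ in modulus. So the frequency localized kernel is $O(\alpha^{-C}\langle t\rangle^{-4/3})$, which gives the exponent $7/2$.

For (b), use Bernstein's inequality in $x$ and, for fixed $\xi$, the Strichartz and Bernstein inequalities for $e^{it\xi\Delta_y}$. Part (c) follows from Plancherel's theorem and Cauchy-Schwarz, because $\int\delta(\tau-\phi(\zeta)-\phi(\zeta_0-\zeta))\,d\zeta\lesssim m/v$, the integral being taken over the interacting frequencies.
\end{proof}

Let $\psi_1,\psi_2,\psi_3$ be real polynomials on $\R^d$ of degree at most three, with coefficients $O(1)$. Let $U_j\subset B(0,C)$ be convex. We impose two conditions on fixed neighbourhoods of the $U_j$, with a parameter $0<\kappa\le1$.
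\begin{enumerate}
\item[(T)] $|(\nabla\psi_1(z_1)-\nabla\psi_3(z_3))\wedge(\nabla\psi_2(z_2)-\nabla\psi_3(z_3))|\gtrsim1$ for all $z_1,z_2,z_3$.
\item[(K)] If a unit vector $w$ satisfies $\partial_w\psi_1(z_1)=\partial_w\psi_2(z_2)=\partial_w\psi_3(z_3)$ for some $z_1,z_2,z_3$, then there are two indices $j$ for which $|\partial_w^2\psi_j|+|\partial_w^3\psi_j|\ge\kappa$ everywhere.
\end{enumerate}
We call $\psi_j$ \emph{$\kappa$-dispersive} if one of its coefficients of degree two or three has modulus at least $\kappa$.

\begin{prop}\label{restr}
Let $d\ge3$ and assume \textup{(T)} and \textup{(K)}. Let $S_j=|E_{\psi_j}f_j|$, where $f_j$ is Hilbert space valued, supported in $U_j$, and $\|f_j\|\le1$.
\begin{enumerate}
\item[(i)] If $0<\sigma_j\lesssim1$, $\sigma=\sigma_1\sigma_2\sigma_3$ and $\E=\{S_j\ge\sigma_j,\ j=1,2,3\}$, then
\[
|\E|\,\sigma\lesssim\sigma^{-\e}\min\big(1,\kappa^{-1}(\max_j\sigma_j)^c\big).
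\]
\item[(ii)] If $\psi_j$ is $\kappa$-dispersive, then $\|S_j\|_8\lesssim\kappa^{-1}$.
\item[(iii)] If all three phases are $\kappa$-dispersive, then $\int(S_1S_2S_3)^{1-\theta}\lesssim\kappa^{-\e}$.
\end{enumerate}
\end{prop}
The proof is given in the appendix.

\section{The key bilinear estimate}\label{sec:key}
Let $N_{\max}$ and $N_{\min}$ be the largest and the smallest of $N_0,N_1,N_2$.

\begin{thm}\label{key}
There are $p<2$ and $c>0$ such that
\[
\|\I P_{N_0}\partial_x(uv)\|_{X_{N_0}}\lesssim\frac{N_0}{N_{\max}}\Big(\frac{N_{\min}}{N_{\max}}\Big)^cN_{\min}^{s_c}\|u\|_{X_{N_1}}\|v\|_{X_{N_2}} .
\]
\end{thm}

\begin{proof}[Proof of Theorems \ref{main} and \ref{scat}]
Let $s\ge\min(0,s_c)$. Since $1+s+s_c\ge0$, summing Theorem \ref{key} gives
\begin{equation}\label{tame}
\|\I\partial_x(uv)\|_{X^s}\lesssim_s\|u\|_{X^s}\|v\|_{X^{s_c}}+\|u\|_{X^{s_c}}\|v\|_{X^s}.
\end{equation}
The contraction principle, together with \eqref{tame} for $s=s_c$ and $s=0$, proves Theorem \ref{scat}.

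For Theorem \ref{main}, choose $M\geq1$ and $\mathcal U$ so that $P_{>M}u_0$ is small in $\dot H^{s_c}$ for all $u_0\in\mathcal U$. Put $w=U(t)P_{\le M}u_0$. We look for $u=w+v$ with
\[
v=U(t)P_{>M}u_0+\I\partial_x(v^2)+\I\big(1_{[-T,T]}\partial_x(2wv+w^2)\big).
\]
For $N\gg M$, Proposition \ref{str}(c) in the $\xi$-direction gives $\|wP_Nv\|_2\lesssim_MN^{-1}\|w(0)\|_2\|P_Nv\|_{X_N}$. For $N\lesssim M$ we use Bernstein's inequality. Since $\|\I P_NF\|_{X_N}\lesssim\|P_NF\|_{L^1_tL^2}$, we obtain for $T\le1$ and $s>-1$
\[
\|\I(1_{[-T,T]}\partial_x(wv))\|_{X^s}\lesssim_{M,s}T^{1/2}\|w(0)\|_2(\|v\|_{X^s}+\|v\|_{X^{s_c}}).
\]
The term containing $w^2$ is $O_{M,s}(T\|w(0)\|_2^2)$. So for small $T$ we have a contraction on a small ball of $X^{s_c}$ if $d=3$, and of $X^{s_c}\cap X^0$ if $d\ge4$. Its fixed point is analytic and Lipschitz in $u_0$.

If $u_0\in H^\infty$, the same estimates with $s=0$ and $s=d+3$ show that $u\in C([-T,T];H^{d+3})$. Hence $u$ is the classical solution.
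\end{proof}

\subsection{Reductions}\label{sec:red}
By scaling let $N_{\max}=1$, and put $\mu=N_{\min}$. We number the three waves so that $u_1,u_2$ have frequency $\sim1$ and $u_3$ has frequency $\sim\mu$. For $d=3$, the triples
\begin{equation}\label{sing}
\zeta_1=(s,\eta),\qquad\zeta_2=(-s,\eta),\qquad\zeta_3=(0,-2\eta),\qquad|s|=|\eta|>0,
\end{equation}
and their permutations are called \emph{singular}.

\begin{prop}\label{tri}
Let $u_j$ be step waves with $[u_j]\le1$.
\begin{enumerate}
\item[(A)] Let all $u_j$ be temporal. If $d=3$, let the product of the supports of the data have distance $\gtrsim1$ from the singular triples. If $\partial_x$ is applied to the wave of frequency $N_0$, the resulting form $\Lambda$ is $O(N_0\mu^{s_c+c}\min_j[u_j]_\infty^c)$.
\item[(B)] Let $d=3$, and let the data be supported in a sufficiently small neighbourhood of a triple \eqref{sing} with $|s|\sim1$. Let $u_3$ be temporal. Then $|\Lambda|\lesssim[u_i]_\infty^c$ for $i=3$, and also for $i\in\{1,2\}$ if $u_i$ is lateral.
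\end{enumerate}
\end{prop}
We call $i$ \emph{admissible} if a gain $[u_i]_\infty^c$ is asserted for it.

\begin{proof}[Proof of Theorem \ref{key}]
The $q$-variation of $U(-t)\I\mathcal N(t)$ is comparable to the supremum of $|\int\mathcal Nw|$ over temporal step waves $w$ with $\sum\|f_k\|^{q'}\le1$. Suppose that $|\int\mathcal Nw|\le A[w]_\infty^c$ whenever $[w]\le1$. Sorting the steps by their size, we see that the $p$-variation is $O(A)$ if $p'<2+2c$. Without the factor $[w]_\infty^c$ we still control the $2$-variation.

By \eqref{steps} with $q=2$, part (A) therefore bounds the output in $V^p_{N_0,t}$ by the $V^2$ norms of the inputs. This finishes the proof unless $d=3$ and $\mu\sim1$.

In that case insert a smooth partition of unity with supports of small diameter $c_*$. Part (A) handles the terms at distance at least $c_*$ from the singular triples. In the other terms, $\Lambda-\Lambda_{c_*}$ obeys the same bound by Proposition \ref{high}(i) below. What remains are finitely many forms
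\[
\int\Pi_1u_1\,\Pi_2u_2\,\Pi_3u_3 ,
\]
where $\Pi_j$ is a space-time multiplier with a smooth symbol supported within $O(c_*)$ of $(\phi(\zeta_j),\zeta_j)$, and $\zeta_j$ is as in \eqref{sing}.

We now use the norm of $\sum_\ell V^p_{N,\ell}$ for the inputs. The operator $\Pi_3$ annihilates the lateral components, because $|\xi|\gtrsim1$ on their supports. If $\Pi_1$ or $\Pi_2$ does not annihilate a component with $\ell=y\cdot e$, then $\eta\cdot e\gtrsim1$ on its support. The cutoffs $1_{I_k}(\ell)$ shift frequencies only in the direction $e$, and $|\partial_e\phi|\sim1$ where $|\xi|\sim\eta\cdot e\sim1$. So only the data within $O(c_*)$ of $\zeta_j$ contribute. Each $\Pi_j$ has an integrable kernel, and translates of step waves are step waves. Hence (B) applies.

Let $\mathcal N$ be the corresponding part of the nonlinearity, and normalize the inputs. Part (B) bounds $\I\mathcal N$ in $V^2_{N_0,t}$, and even in $V^p_{N_0,t}$ if the test function has index $3$.

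Suppose that the test function has index $1$ or $2$. After a symmetry of the coordinates, $\eta=(r,\eta')$ satisfies $r\ge|\eta|/2$ on the support of $\widehat{\mathcal N}$. There
\[
\tau-\phi(\zeta)=m\cdot(r-r_0),\qquad r_0=(\tau/\xi-\xi^2-\eta'^2)^{1/2},\qquad m=-\xi(r+r_0),
\]
and $m$ is smooth and nonvanishing. One input is in $L^\infty_{y_1}L^2$ and the other is bounded, so we may define
\[
\mathsf u(y_1)=\int_0^{y_1}e^{i(y_1-s)r_0(D)}\big(m(D)^{-1}\mathcal N\big)(s)\,ds .
\]
The functions $e^{iy_1r_0(D)}g$ which occur here are free waves $Ef$ with $\|f\|\sim\|g\|$. Thus $\mathsf u=E[f(y_1)]$, and the $p$-variation of $f$ is computed by testing against lateral step waves. By (B) it is $O(1)$.

Let $\Pi$ be a smooth cutoff to a small neighbourhood of the support of $\widehat{\mathcal N}$, equal to one on that support. Then $\Pi\mathsf u$ is bounded in $V^p_{N_0,y_1}$, hence in $L^\infty_tL^2$, and $(\partial_t+\partial_x\Delta)\Pi\mathsf u=\mathcal N$. Consequently $\I\mathcal N=\Pi\mathsf u-U(t)(\Pi\mathsf u|_{t=0})$ is bounded in $V^p_{N_0,y_1}+V^p_{N_0,t}$.
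\end{proof}

It remains to prove Proposition \ref{tri}. Let $c_1$ be a small constant, to be chosen last. By restricting the data, we decompose into products $R=R_1\times R_2\times R_3$ of boxes with sides $\sim c_1\gamma\times c_1\mu\times\dots\times c_1\mu$, on which
\[
\max_j|\xi_j|\sim\alpha,\qquad|\xi_3|+\alpha\mu\sim\gamma .
\]
Here $\alpha$ and $\gamma$ are dyadic. We put
\[
\rho=\alpha\mu,\qquad L_0=c_1\gamma ,
\]
and note that $\rho\lesssim\gamma\lesssim\rho^{1/2}$. In (B) there are $O(1)$ products and all parameters are $\sim1$. In (A) only products meeting $\{\sum\zeta_j=0\}$ matter. For fixed $\alpha,\gamma$ there are $O(\rho^{-C})$ of them, and each $R_1$ and each $R_2$ occurs $O(1)$ times. In every case $|\xi_j|\sim\alpha$ on $R_j$ for at least two indices.

The derivative in (A) costs at most $CN_0\gamma/\mu$. So it suffices to prove on each $R$ that
\begin{equation}\label{goal}
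|\Lambda|\lesssim\gamma^{-1}\mu^{s_c+1}\rho^{1/8},\qquad|\Lambda|\lesssim\rho^{-C}[u_i]_\infty^c\quad(i\text{ admissible}).
\end{equation}
Indeed, we sum the first bound over $R$ by Cauchy-Schwarz and the second one trivially. A geometric mean with small weight on the second bound can then be summed over $\alpha$ and $\gamma$.

From now on $[u_j]\le1$ and the data of $u_j$ are supported in $R_j$.

\section{Proof of the key bilinear estimate: Case 1}\label{sec:1}
We first treat high modulations.

\begin{prop}\label{high}
Let $L\lesssim1$ and $L\le L'\le\infty$, and let $C_0$ be a large constant.
\begin{enumerate}
\item[(i)] $|\Lambda_{L'}-\Lambda_L|\lesssim(\rho L)^{-C}\min_j\sup_k\|f_{j,k}\|_{L^1}^c$.
\item[(ii)] $|\Lambda-\Lambda_L|\lesssim L^{-1/2}\mu^{s_c+1}$.
\item[(iii)] If $\gamma\ge C_0\rho$, then $\Lambda_{L_0}=0$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{mod}, $\Lambda_{L'}-\Lambda_L$ is a sum of three integrals $\int g_1g_2g_3$. In each of them $|g_j|\le2Su_j$ and $\|g_j\|_\infty\lesssim\sup_k\|f_{j,k}\|_{L^1}$, and one factor is $O(L^{-1/2})$ in $L^2$. One of the other two factors has $|\xi|\sim\alpha$. As $\frac12+\frac14+\frac27=\frac{29}{28}$, Proposition \ref{str}(a) gives $\|g_1g_2g_3\|_{28/29}\lesssim(\rho L)^{-C}$. Interpolation with $L^\infty$ proves (i).

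For (ii) we need $\|Su_k\,Su_l\|_2\lesssim\mu^{(d-2)/2}$ for $k\ne l$. If $\mu\sim1$, this is the $L^4$ bound, so let $\mu\ll1$. For the pairs $(1,3)$ and $(2,3)$ apply Proposition \ref{str}(c) in the $\xi$-direction. For the pair $(1,2)$ apply Proposition \ref{str}(b) if $\gamma\le C_0\rho$.

If $\gamma\ge C_0\rho$, then $\alpha$ and $\mu$ are small and $|\xi_3|\sim\gamma$. In this case
\[
\nabla_\eta\phi(\zeta_1)-\nabla_\eta\phi(\zeta_2)=-2(\xi_1+\xi_2)\eta_2+O(\rho),
\]
and Proposition \ref{str}(c) applies with $v\sim\gamma$ and $m\lesssim\gamma\mu^{d-2}$. Moreover, when $\sum\zeta_j=0$ we have
\[
\sum\phi(\zeta_j)=3\xi_1\xi_2\xi_3+\xi_2(|\eta_2|^2-|\eta_1|^2)+\xi_3(|\eta_3|^2-|\eta_1|^2).
\]
The last term has size $\gamma$ and dominates, which proves (iii).
\end{proof}

Thus $\Lambda-\Lambda_{L_0}$ satisfies \eqref{goal}. We may assume from now on that $\gamma\sim\rho$ and that $R$ contains an $L_0$-resonant triple. It suffices to show
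\begin{equation}\label{goal2}
|\Lambda_{L_0}|\lesssim\alpha^{-1/2}\mu^{s_c+1/4}\rho^{-\e},\qquad|\Lambda_{L_0}|\lesssim\rho^{-C}[u_i]_\infty^c\quad(i\text{ admissible}).
\end{equation}

\section{Proof of the key bilinear estimate: Case 2}\label{sec:2}
\subsection{Transversal boxes}
\begin{defn}
Let $0<\lambda\lesssim1$, $\vv\gtrsim1$ and $B\in GL_d(\R)$, with $\vv\|B^{-1}\|\lesssim\lambda^{-1}$. Let $Q=Q_1\times Q_2\times Q_3\subset R$ with $Q_j\subset\zeta_j^0+B[-1,1]^d$, and put $\Psi_j(z)=\lambda^{-1}\phi(\zeta^0_j+Bz)$. We call $Q$ a \emph{transversal box} if the coefficients of degree two and three of the $\Psi_j$ are $O(1)$, and if $p_j=\nabla\Psi_j(z_j)$ satisfy
\begin{equation}\label{tr}
|p_1-p_3|\sim|p_2-p_3|\sim|(p_1-p_3)\wedge(p_2-p_3)|\sim\vv\qquad\text{for all }z_j\in[-2,2]^d .
\end{equation}
\end{defn}
Moving the $z_j$ by $\delta$ changes the quantities in \eqref{tr} by $O(\delta\vv)$. So it suffices to check \eqref{tr} at the interacting triples, after cutting $Q$ into $O(1)$ smaller boxes and discarding those which do not contribute. We do this without further comment.

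Choose a unit vector $\nn$ with $p_k-p_3=d_k\vv\nn+O(1)$ and $|d_k|\sim1$ for $k=1,2$. Cut each $Q_j$ into \emph{slabs} $\{m_j\le\vv\,\nn\cdot z<m_j+1\}$, $m_j\in\mathbb Z$. A product $\Omega$ of three slabs $\Omega_j$ is a \emph{cell}. We write
\[
|\Omega|=|\det B|/\vv,\qquad W=|\Omega|^{1/2}/\lambda .
\]
Subtract the common linear function $\nabla\Psi_3(0)\cdot z$ from the $\Psi_j$, stretch the direction $\nn$ by the factor $\vv$, and recentre. Up to constants, this gives the \emph{normalized phases} $\psi_j$ of the cell. They have bounded coefficients and satisfy (T).

\begin{lem}\label{cell}
Let $Q$ be a transversal box.
\begin{enumerate}
\item[(a)] Fix $\tau\in\R$ and $L>0$, and let $K=1+L/\lambda$. Consider the cells containing a triple with $|\sum\zeta_j|+|\sum\phi(\zeta_j)-\tau|\lesssim L$. Each slab of $Q_1$ or $Q_2$ belongs to $O(K^2)$ of them. If $|p_1-p_2|\ge\delta\vv$, each slab of $Q_3$ belongs to $O(K^2/\delta)$ of them.
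\item[(b)] The normalized phases satisfy \textup{(K)} and are $\kappa$-dispersive for some $\kappa\gtrsim\alpha\lambda^3$.
\item[(c)] Suppose that they satisfy \textup{(K)} and are $\kappa$-dispersive for a given $\kappa$. If $|g_j|\le|Ef_j|$, where $f_j$ is Hilbert space valued, supported in $\Omega_j$, and $\|f_j\|\le1$, then
\[
\int|g_1g_2g_3|\lesssim W\kappa^{-\e}\min_j\big(|\Omega|^{-1/2}\|g_j\|_\infty\big)^\theta .
\]
\end{enumerate}
\end{lem}
\begin{proof}
By Taylor's formula, the two constraints in (a) determine $m_1+m_2+m_3$ and $d_1m_1+d_2m_2$ up to $O(K)$. This gives (a).

For a unit vector $w=(w_0,w')$ we have $\partial_w^3\phi=6w_0$ and $\partial_w^2\phi=2\xi+O(|w_0|)$. So $|\partial_w^2\phi|+|\partial^3_w\phi|\gtrsim\alpha$ near two of the $R_j$, and $\partial_\xi^3\phi=6$ everywhere. A unit vector in the normalized coordinates has length $\gtrsim\lambda$ in frequency space. This gives (b).

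Part (c) is Proposition \ref{restr}(iii) after the change of variables.
\end{proof}

\begin{lem}\label{window}
Let the $u_j$ be temporal. Consider a family of transversal boxes with common parameters $\lambda,W$ and $\kappa$ as in Lemma \ref{cell}\textup{(c)}. Suppose that for each $\tau$, the cells containing a triple with $\sum\zeta_j=0$ and $|\sum\phi(\zeta_j)-\tau|\lesssim\lambda$ have boundedly overlapping slabs for two of the three indices. Suppose also that the data of $u_1$ are supported in a set which meets each slab in measure at most $\delta|\Omega|$. Then
\[
\sum_Q|\Lambda_L(u_1^{Q_1},u_2^{Q_2},u_3^{Q_3})|\lesssim W\kappa^{-\e}\delta^\theta\log^3(2+L/\lambda).
\]
\end{lem}
\begin{proof}
If $L\le\lambda$, apply Lemma \ref{cell}(c) and Cauchy-Schwarz. Otherwise write $u_{\le L}=u_{\le\lambda}+\sum_{|n|\lesssim L/\lambda}g_n$, where $g_n$ is the part of $u_{\le L}-u_{\le\lambda}$ with $n\lambda\le\tau-\phi(\zeta)<(n+1)\lambda$. By \eqref{mod} and Cauchy-Schwarz on dyadic blocks of $n$,
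\[
\sum_n\lambda^{1/2}\|g_n\|_2\lesssim\log(2+L/\lambda).
\]
Cauchy-Schwarz in the variable $\tau-\phi(\zeta)$ dominates $|g_n|$ by a Hilbert space valued free wave with data of norm $O(\lambda^{1/2}\|g_n\|_2)$. This is compatible with restriction to slabs. For each choice of three pieces, $\sum\phi(\zeta_j)$ is determined up to $O(\lambda)$, so the first argument applies.
\end{proof}

\subsection{The transversal regions}
Let $\sum\zeta_j=0$ and $v_j=\nabla\phi(\zeta_j)$. The $\eta$-part of $(v_1-v_3)\wedge(v_2-v_3)$ equals
\begin{equation}\label{etaw}
-4(\xi_1^2+\xi_1\xi_2+\xi_2^2)\,\eta_1\wedge\eta_2 .
\end{equation}
Write $\eta=(r,\eta')\in\R\times\R^{d-2}$, $a=\xi+r/\sqrt3$ and $b=\xi-r/\sqrt3$. Then
\[
\phi=\tfrac12(a^3+b^3)+\xi|\eta'|^2 .
\]
If all $\eta_j'$ vanish, then $\sum\phi(\zeta_j)=\Phi$ and the $(a,b)$-component of the wedge product is $-\frac94FG$, where
\begin{equation}\label{FG}
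\Phi=\tfrac32(a_1a_2a_3+b_1b_2b_3),\qquad F=\sum_ja_jb_j=\sum_j\big(\xi_j^2-\tfrac13r_j^2\big),\qquad G=a_1b_2-a_2b_1 .
\end{equation}
Assume that all $\zeta_j\ne0$ and that not all $\xi_j$ vanish. If $G=0$, then $\zeta_j=t_j\zeta$ and $\Phi=3t_1t_2t_3\phi(\zeta)\ne0$. Hence, among such triples, the resonant ones with collinear $v_j$ form the set
\[
\mathcal D=\Big\{\sum\zeta_j=0,\ \sum\phi(\zeta_j)=0,\ \eta_1\wedge\eta_2=0,\ \sum(3\xi_j^2-|\eta_j|^2)=0\Big\}.
\]
The singular triples belong to $\mathcal D$. We choose small constants $c_2\gg\mu_0\gg\alpha_0$.

\begin{ass}\label{ass1}
We are in situation (A), and one of the following holds.
\begin{enumerate}
\item[(a)] $\mu\le\mu_0$, and $|3\xi_1^2-|\eta_1|^2|\ge c_2$ on $R_1$.
\item[(b)] $\mu>\mu_0$ and $\alpha\le\alpha_0$.
\item[(c)] $\mu>\mu_0$, $\alpha>\alpha_0$, and $R$ lies outside a fixed neighbourhood of $\mathcal D$.
\end{enumerate}
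\end{ass}

\begin{prop}
Under Assumption \ref{ass1}, the estimates \eqref{goal2} hold.
\end{prop}
\begin{proof}
We claim that $R$ is a transversal box with $B\sim\operatorname{diag}(\alpha\mu,\mu,\dots,\mu)$, $\lambda=\alpha\mu^2$ and $\vv=1/\mu$. Substitute $\xi=\alpha\tilde\xi$. Then $\phi=\alpha\phi_\alpha$ with $\phi_\alpha=\alpha^2\tilde\xi^3+\tilde\xi|\eta|^2$, and $|\tilde\zeta_3|\sim\mu$. With $v_j=\nabla\phi_\alpha(\tilde\zeta_j)$, we must show that
\[
|v_1-v_3|\sim|v_2-v_3|\sim1,\qquad|(v_1-v_3)\wedge(v_2-v_3)|\sim\mu
\]
at $L_0$-resonant triples.

In case (a), $|\tilde\xi_1|\sim1$. The Hessian $H$ of $\phi_\alpha$ at $\tilde\zeta_1$ has determinant $2^d\tilde\xi_1^{d-2}(3\xi_1^2-|\eta_1|^2)$, so it is uniformly invertible. Also
\[
v_1-v_3=\tfrac12H\tilde\zeta_1+O(\mu^2),\qquad v_2-v_1=H\tilde\zeta_3+O(\mu^2).
\]
Resonance gives $|v_1\cdot\tilde\zeta_3|\ll\mu$, whereas $|v_1\cdot\tilde\zeta_1|=3|\phi_\alpha(\tilde\zeta_1)|\sim1$. Thus $|\tilde\zeta_1\wedge\tilde\zeta_3|\sim\mu$, and the claim follows.

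In case (c) the claim follows by compactness, if $c_1$ is small. The same is true in case (b). Indeed, \eqref{etaw} and \eqref{FG} persist for the limiting phase $\phi_0$, with $F=-\frac13\sum r_j^2\neq0$, so that this phase has no collinear resonant triples.

Now $W\sim\alpha^{-1/2}\mu^{(d-3)/2}$ and $\kappa\gtrsim\rho^C$. Lemmas \ref{cell}(a) and \ref{window} give the first bound in \eqref{goal2}. There are $O(\rho^{-C})$ cells, and $|\Omega|^{-1/2}\|(u_i^{\Omega_i})_{\le L_0}\|_\infty\lesssim[u_i]_\infty$. So Lemma \ref{cell}(c) gives the second bound.
\end{proof}

\section{Proof of the key bilinear estimate: Case 3}\label{sec:3}
By compactness, and since $c_1$ is chosen last, only the following cases remain.

\begin{ass}\label{ass2}
One of the following holds.
\begin{enumerate}
\item[(a)] (Cone case.) $\mu\le\mu_0$, and $|3\xi_1^2-|\eta_1|^2|\le2c_2$ on $R_1$.
\item[(b)] (Compact case.) $\mu,\alpha\sim1$, and $R$ lies in a sufficiently small neighbourhood of a point of $\mathcal D$. If $d=3$, this base point is singular exactly in situation (B).
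\end{enumerate}
\end{ass}
In both cases $\alpha\sim1$ and $\rho\sim\mu$.

\subsection{The Whitney decomposition}
We regard $a=(a_j)$ and $b=(b_j)$ as vectors in $\R^3$ with entries summing to zero. If $F=0$ and $G\ne0$, then
\[
b=\omega(a_2-a_3,\,a_3-a_1,\,a_1-a_2),\qquad\omega=-G/|a|^2 .
\]
For $\{j,k,l\}=\{1,2,3\}$, let $J_j$ be the Jacobian of $(\Phi,F)$ with respect to $(a_k,b_k)$ for fixed $(a_j,b_j)$. Direct computation then gives
\begin{equation}\label{alg}
b_j^2=\omega^2(2|a|^2-3a_j^2),\qquad|a_k^2-a_l^2|=\Big|\frac{a_jb_j}\omega\Big|,\qquad|J_j|=\frac3{2\omega^2}\big|a_jb_j(b_j-9\omega^4a_j)\big| .
\end{equation}

On $\mathcal D$ we have $a_jb_jr_j\ne0$. Indeed, $a_1=0$ gives $b=\omega a_2(2,-1,-1)$ and hence $\Phi\ne0$. The same argument works with $a$ and $b$ interchanged. If $r_1=0$, then $\Phi=0$ reads $3\xi_2\xi_3=r_2^2$, and $F=0$ becomes $\xi_1^2+(\xi_2-\xi_3)^2=0$, which is impossible.

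Since $G\ne0$, at most one $J_j$ vanishes. In the compact case we fix an index $j_*$ such that $J_j\ne0$ at the base point for $j\ne j_*$. At a singular triple $3\omega^2=1$, so no $J_j$ vanishes, and we take $j_*=3$. We also take $j_*=3$ in the cone case.

We first decompose the angle between the lines $\R\eta_1$ and $\R\eta_2$:
\[
\Lambda_L=\sum_{\nu\lesssim\mu}\Lambda_L^\nu,\qquad\Lambda^\nu_L=\sum_{(\Gamma,\Gamma')}\Lambda_L(u_1^\Gamma,u_2^{\Gamma'},u_3).
\]
Here $\nu$ is dyadic, and $\Gamma,\Gamma'$ are sectors in $\eta$ of aperture $\nu$ on which this angle is $\sim\nu$. Each sector occurs $O(1)$ times. The sum converges because step waves lie in $L^2$ and $\|u_2^{\Gamma'}\|_\infty\lesssim\nu^{1/2}[u_2^{\Gamma'}]$.

Fix $(\Gamma,\Gamma')$ and rotate $\eta$ so that $|\eta_1'|+|\eta_2'|\lesssim\nu$. We regard $F$ and $G$ as functions of $\zeta_1,\zeta_2$, with $\zeta_3=-\zeta_1-\zeta_2$. In the compact case put $\beta=1$.

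In the cone case, orient the $r$-axis so that $|a_1|\sim1$ and $|b_1|\lesssim c_2$. Fix $\beta\sim\mu+|b_1|$. Since $R$ contains a resonant triple, $|a_3|\ll\mu$, and therefore $|\eta_3|\sim\mu$. From
\[
F=a_1(b_1-b_2)+a_3(b_3-b_2),\qquad G=a_3b_1-a_1b_3
\]
we obtain
\begin{equation}\label{cone}
|F|\lesssim\beta,\quad|G|\lesssim\mu;\qquad|F|\sim\beta\ \text{ if }\beta\gg\mu;\qquad|G|\sim\mu\ \text{ if }\nu\ll\mu .
\end{equation}

Let $h_1\sim c_1\mu$ be dyadic. Choose a dyadic $h_0\le h_1$ with $h_0\gtrsim\min(h_1,\nu\beta^{-1/2})$. Unless stated otherwise we take the \emph{minimal choice} $h_0\sim\min(h_1,\nu\beta^{-1/2})$. Starting from cubes of side $h_1$ in $(a_1,b_1,a_2,b_2)$, bisect each cube until its side $h$ equals $h_0$ or $|F|\ge h$ on it. We call the cube \emph{outer} if $h>h_0$, and \emph{inner} otherwise. If $h<h_1$, then $|F|\lesssim h$ on the cube. Put
\[
\lambda=\nu^2+\beta h^2,
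\]
so that $\lambda^{1/2}\lesssim h$. Cut the ranges of $a_1$ and $a_2$ further into intervals of length $\sim\lambda^{1/2}$. This yields products $Q_1\times Q_2$.

For temporal waves we may restrict $u_3$ to $Q_3=-(Q_1+Q_2)$. If a lateral wave is present, we take the $3L$-neighbourhood of this set instead. In that case we will only use $L\ll\lambda^{1/2}$.

\begin{lem}\label{geom}
The outer boxes are transversal, and so are the inner ones if $h_0$ is minimal. The parameters are
\[
B\sim\operatorname{diag}(\lambda^{1/2},h,\lambda^{1/2},\dots,\lambda^{1/2}),\qquad\vv=\lambda^{-1/2},\qquad W\lesssim\mu^{-1/4}\lambda^{(d-3)/4},
\]
where $B$ is written in the coordinates $(a,b,\eta')$. For fixed $h$ and $\tau$, consider the boxes containing a triple with $|\sum\zeta_j|+|\sum\phi(\zeta_j)-\tau|\lesssim\lambda^{1/2}$. For each $j\ne j_*$, their factors $Q_j$ have bounded overlap.
\end{lem}
\begin{proof}
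The bounds on the second and third derivatives follow from $|\partial_b^2\phi|\lesssim\beta$, $|\eta'|\lesssim\lambda^{1/2}$, $\beta h^2\le\lambda$ and $h\lesssim\beta$.

For $k=1,2$, the components of $\nabla\phi(\zeta_k)-\nabla\phi(\zeta_3)$ in $a$, $b$ and $\eta'$ have sizes $\sim1$, $O(\beta^2)$ and $O(\nu)$, respectively. In the compact case we use \eqref{alg} here. So $|p_k-p_3|\sim\vv$.

The $(a,b)$-component of the wedge product in \eqref{tr} is a constant times $\lambda^{-3/2}h(FG+O(\nu^2))$. By \eqref{cone}, $|FG|\lesssim\beta h$. Hence this component is $O(\vv)$, and so are all the others. On an outer box we have $|FG|\sim\beta h$ and $\lambda\sim\beta h^2$, which gives the lower bound. On an inner box with minimal $h_0$ we have $\lambda\sim\nu^2$. The lower bound then follows from \eqref{etaw}, because all diagonal entries of $B$ are $\gtrsim\lambda^{1/2}$. Finally, $W^2\sim h\lambda^{(d-4)/2}$ and $h\le(\lambda/\beta)^{1/2}$.

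The boxes in the last assertion satisfy $\Phi=\tau+O(\lambda^{1/2})$, and $F=O(h)$ unless $h=h_1$. In the compact case, bounded overlap follows from $J_j\ne0$. In the cone case fix $\zeta_1$. Then
\[
|\partial_{a_2}\Phi|\sim|\partial_{b_2}F|\sim1,\qquad\partial_{b_2}\Phi=O(\beta^2),\qquad\partial_{a_2}F=O(\beta).
\]
Since $\beta$ is small, $a_2$ is determined up to $O(\lambda^{1/2})$ and $b_2$ up to $O(h)$. If $h=h_1$, the latter is automatic. This is stable as $\zeta_1$ varies in $Q_1$, and the same holds with $1$ and $2$ interchanged.
\end{proof}

The $\eta'$-components of the $p_j$ are $O(1)$, so we may and do choose $\nn$ in the $(a,b)$-plane. Each slab then lies in the product of a planar strip of width $\sim\lambda$ and a cube of side $\sim\lambda^{1/2}$ in $\eta'$. The data of $u_1^\Gamma$ occupy a fraction $O(\nu/\lambda^{1/2})$ of it.

In the compact case $|p_1-p_2|\sim\vv$ by \eqref{alg}. So in both cases Lemmas \ref{cell}(a) and \ref{geom} control the overlap of the slabs with $j\ne j_*$. In particular Lemma \ref{window} applies for each $h$.

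\subsection{Dimension $d\ge4$}
Here we can afford the value $\kappa\gtrsim\lambda^3$ of Lemma \ref{cell}(b). Lemma \ref{window}, Cauchy-Schwarz in $(\Gamma,\Gamma')$, and $\lambda\lesssim\mu^2$ give
\[
|\Lambda^\nu_{L_0}|\lesssim\sum_h\mu^{-1/4}\lambda^{(d-3)/4-\e}(\nu/\lambda^{1/2})^\theta\lesssim\mu^{s_c+1/4-2\e}(\nu/\mu)^\theta .
\]
Summing over $\nu$ proves the first bound in \eqref{goal2}. There are $O(\nu^{-C})$ cells, so Lemma \ref{cell}(c) also gives $|\Lambda^\nu_{L_0}|\lesssim\nu^{-C}[u_i]_\infty^c$. A geometric mean of the two estimates is summable in $\nu$, and this proves the second bound.

\subsection{Dimension three: estimates on cells}
Now let $d=3$. We need a value of $\kappa$ which does not deteriorate as $\lambda\to0$. Put $\lambda_*=c\mu^{10}$. For $\lambda\gtrsim\lambda_*$, Lemma \ref{cell}(b) gives $\kappa\gtrsim\mu^C$.

\begin{lem}\label{curv}
Let $\lambda\lesssim\lambda_*$. The cells of the transversal boxes satisfy \textup{(K)} with $\kappa\gtrsim\mu$. Their phases are $c\mu$-dispersive, except possibly $\psi_3$ in situation \textup{(B)}. Moreover, on every box containing a $\lambda^{1/2}$-resonant triple, whether transversal or not,
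\begin{equation}\label{sep}
|\partial_a\phi(\zeta_k)-\partial_a\phi(\zeta_l)|\gtrsim\mu^3\qquad(k\ne l).
\end{equation}
\end{lem}
\begin{proof}
We have $h\ll\mu$. So the box lies within $O(h)$ of a triple with $\eta_j'=0$, $F=0$ and $|\omega|\sim|b|\sim\mu$. By \eqref{alg}, the gradients at this triple lie on a line of direction $(1,-3\omega^2,0)$.

A unit vector $w$ as in (K) has a component of size $\gtrsim1$ orthogonal to $\nn$. It corresponds to a vector of length $\gtrsim\lambda^{1/2}$ in frequency space, whose direction is $(3\omega^2\mathsf x,\mathsf x,\mathsf y)+O(h)$ with $\mathsf x^2+\mathsf y^2\sim1$. The second derivative of $\phi$ in this direction, at $\zeta_j$, is
\[
(27\omega^4\mathsf x^2+\mathsf y^2)a_j+(3\mathsf x^2+\mathsf y^2)b_j+O(h).
\]
As $a\perp b$, the main terms form a vector of length $\gtrsim\mu$. Its entries sum to zero, so two of them are $\gtrsim\mu$ in modulus. This is (K).

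Taking $\mathsf y=0$ and $\mathsf x=0$ shows that $\psi_j$ is $c\mu$-dispersive if $|9\omega^4a_j+b_j|+|a_j+b_j|\gtrsim\mu$. This holds in the cone case, where $\omega$ is small. In the compact case it can fail at the base point only if $3\omega^2=1$ and $\xi_j=0$. Then $|a|=|b|$, that is, $\sum\xi_lr_l=0$. If, say, $j=3$, it follows that $r_1=r_2$, and $F=0$ gives $\xi_1^2=r_1^2$. So the base point is singular.

In the compact case \eqref{sep} follows from \eqref{alg}. In the cone case only the pair $(1,2)$ needs proof. Since $|F|\ll\mu$, we have $|b_1-b_2|\ll\mu$, so $|b_j|\sim\mu$ for all $j$. Resonance now forces $|a_3|\sim\mu^3$, whence $|a_1^2-a_2^2|\sim\mu^3$.
\end{proof}

By a \emph{set of angles} we mean a set defined by a condition on $\arg\eta$. It is measured on the circle.

\begin{lem}\label{cell3}
Let the data of $u_j$ be supported in the slabs $\Omega_j$ of a cell, with $[u_j]\le1$. Suppose that for some $j$, each $f_{j,k}$ vanishes outside a set of angles of measure $\vartheta$. Put $\bb=|\Omega|^{-1/2}\sup_k\|f_{j_*,k}\|_{L^1}$. Then, for all $L$ and all admissible $i$,
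\begin{equation}\label{c3}
|\Lambda_L|\lesssim\mu^{-C}\min\big(\bb,\,[u_i]_\infty,\,\vartheta/\lambda^{1/2}\big)^c .
\end{equation}
\end{lem}
\begin{proof}
A set of angles of measure $\vartheta$ occupies a fraction $O(\mu^{-C}\vartheta/\lambda^{1/2})$ of a slab. For $\lambda\gtrsim\lambda_*$ this is trivial. For smaller $\lambda$ it follows by integrating in $\eta'$ first. So \eqref{c3} follows from \eqref{mod} and Lemmas \ref{cell} and \ref{curv}, unless we are in situation (B) and $\lambda\ll1$. We now treat that case, in which $\mu\sim W\sim1$.

Let $(1,k)$ be the direction of the strips in the $(\xi,r)$-plane. By \eqref{sing}, $k$ is small. Parametrize the slabs by
\[
\xi=\xi_j^0+\lambda^{1/2}z_0,\qquad r=r_j^0+k\lambda^{1/2}z_0+\lambda z_1,\qquad\eta'=\lambda^{1/2}z_2 .
\]
To normalize the phases, it suffices to subtract a common multiple of $z_0$. We denote the rescaled physical variables again by $(t,x,y)$. The new $y$ is $(\lambda y_1,\lambda^{1/2}y_2)$, so the planes $y=\mathrm{const}$ are preserved. For $j=1,2$ we have
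\begin{equation}\label{ph}
|\partial_{z_1}\psi_j|\sim|\partial_{z_2}^2\psi_j|\sim1,\qquad\partial_{z_1}^2\psi_j=O(\lambda),\qquad\partial_{z_1}\partial_{z_2}\psi_j=0 .
\end{equation}
Let $g_j$ and $S_j$ be the normalized versions of $|(u_j)_{\le L}|$ and $Su_j$.

\emph{Step 1: a maximal estimate for $S_3$.} For fixed $z_0$, the phase of the $TT^*$ kernel of $E_{\psi_3}$ is, up to a constant,
\[
y_1z_1+y_2z_2+t\xi\lambda^{-1}(r^2+\lambda z_2^2).
\]
If $|t\xi|\ll|y|$, integrate by parts. Otherwise apply van der Corput's lemma in $z_2$. The kernel is thus $O(\langle y\rangle^{-1/2})$ uniformly in $(t,x)$. Young's inequality gives $\|S_3\|_{L^9_yL^\infty_{t,x}}\lesssim1$. Hence, for $\sigma\lesssim1$,
\[
\{S_3\gtrsim\sigma\}\subset\R^2\times Y,\qquad|Y|\lesssim\sigma^{-9}.
\]

\emph{Step 2: a bound with gain.} Let $j\in\{1,2\}$. For fixed $\arg\eta$, the map $(\xi,|\eta|)\mapsto(\xi,\phi)$ has Jacobian $\sim1$. We use Plancherel's theorem in $(t,x)$, integrate in the angle, and rescale. This gives
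\[
\|E_{\psi_j}f\|_{L^\infty_yL^2_{t,x}}\lesssim\min(1,\vartheta/\lambda^{1/2})^{1/2}\|f\|
\]
for data supported on a set of angles of measure $\vartheta$. If $u_j$ is lateral, then on each plane $y=\mathrm{const}$ the function $(u_j)_{\le L}$ is a convex combination of $0$ and the $Ef_{j,k}$. So in that case also $\|g_j\|_{L^\infty_yL^2_{t,x}}\lesssim[u_j]_\infty$. With $\delta=\min_{j=1,2}\|g_j\|_{L^\infty_yL^2_{t,x}}$ we obtain
\begin{equation}\label{s2}
\int_{S_3\sim\sigma}g_1g_2\lesssim\sigma^{-9}\delta .
\end{equation}

\emph{Step 3.} We claim that
\begin{equation}\label{s3}
\int_{S_3\sim\sigma}S_1S_2\lesssim\sigma^{c-1}.
\end{equation}
First restrict $t$ to an interval of length $M=\sigma^{-100}$. By conservation of the $L^2$ norm, the domain of integration then has measure $O(\sigma^{-102})$. So the part where $\min(S_1,S_2)\le\sigma^{102}$ contributes $O(1)$. By Proposition \ref{restr}(ii), the part where $\max(S_1,S_2)\ge\sigma^{1/16}$ contributes $O(\sigma^{-1/2})$. The rest consists of $O(\log^2(2+1/\sigma))$ dyadic level sets. By Proposition \ref{restr}(i), each contributes $O(\sigma^{c-1})$. This proves \eqref{s3} on the interval, with a bound which is bilinear in the norms of the data of $S_1$ and $S_2$.

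Next let $\mathcal J_n=[nM,(n+1)M)$. We treat even and odd $n$ separately. For $j\in\{1,2\}$, let $A_nf$ be the restriction of $E_{\psi_j}(\chi_0f)$ to $\mathcal J_n\times\R\times Y$, where $\chi_0$ is a smooth cutoff equal to one on the slab. By Step 2, $\sum_n\|A_nf\|_2^2\lesssim\sigma^{-9}\|f\|^2$.

For fixed $y,y'$, the $TT^*$ kernel acts on $L^2_{t,x}$ as a Fourier multiplier. The multiplier is an oscillatory integral over a level curve of $\psi_j(z_0,\cdot)$. By \eqref{ph} this curve has curvature $\sim1$, so the multiplier is $O(\langle y-y'\rangle^{-1/2})$. Removing the diagonal blocks $n=n'$ at most doubles the operator norm.

If $|y-y'|\ll M$ and $|t-t'|\ge M$, the kernel is $O((|t-t'|+|x-x'|)^{-10})$, because $|\partial_{z_1}\psi_j|\sim1$. Schur's test in $y$ therefore shows that the operator matrix $(A_nA_{n'}^*)_{n\ne n'}$ has norm $O(|Y|M^{-1/2})=O(\sigma^{41})$.

Thus $\mathbf A=(A_n)_n$ and $\mathbf D=\bigoplus_nA_n$ satisfy $\mathbf A\mathbf A^*\le\mathbf D\mathbf D^*+C\sigma^{41}$. Douglas's lemma \cite{Do} states that $\mathbf A\mathbf A^*\le\mathbf B\mathbf B^*$ implies $\mathbf A=\mathbf B\mathbf C$ with $\|\mathbf C\|\le1$. It provides, for each $f$, data $f_n$ with
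\[
\sum_n\|f_n\|^2\le\|f\|^2,\qquad\sum_n\|A_n(f-f_n)\|_2^2\lesssim\sigma^{41}\|f\|^2 .
\]
Replace the data of $S_1$ and $S_2$ on $\mathcal J_n$ by these functions. The total error is $O(\sigma^{16})$, and the local estimates add up by Cauchy-Schwarz. This proves \eqref{s3}.

\emph{Conclusion.} Since $g_3\lesssim\min(S_3,\bb)$, \eqref{s2} and \eqref{s3} give
\[
\int g_1g_2g_3\lesssim\sum_{\sigma\lesssim1\text{ dyadic}}\min(\sigma,\bb)\min(\sigma^{c-1},\sigma^{-9}\delta)\lesssim\min(\bb,\delta)^{c}.
\]
The quantity $\bb$ provides the gains in \eqref{c3} which concern $u_3$, and $\delta$ provides those which concern $u_1$ and $u_2$.
\end{proof}

\subsection{Dimension three: summation}
\begin{prop}\label{decay}
If $\nu^2\le L\le L_0$, then $|\Lambda^\nu_{L_0}-\Lambda^\nu_L|\lesssim\mu^{-C}(\nu^2/L)^c$.
\end{prop}
\begin{proof}
By Cauchy-Schwarz we may fix $(\Gamma,\Gamma')$. If $L\ge\lambda_*$, Proposition \ref{high}(i) gives the bound $\mu^{-C}\nu^c$, because $\|1_\Gamma f\|_{L^1}\lesssim\nu^{1/2}\|f\|$. So it suffices to estimate $\Lambda^\nu_{2L}-\Lambda^\nu_L$ for $L\le\lambda_*$ and to sum a geometric series.

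Use the decomposition with $h_0\sim(L/\beta)^{1/2}$. On the outer boxes $\lambda\gtrsim L$. We estimate both forms there by \eqref{c3} with $\vartheta\sim\nu$, and sum by Lemmas \ref{cell}(a) and \ref{geom}. The result is
\[
\sum_h\mu^{-C}(\nu/\lambda^{1/2})^c\lesssim\mu^{-C}(\nu^2/L)^{c/2}.
\]

On an inner box, one factor of each term of the difference is $O(L^{-1/2})$ in $L^2$. To the other two we apply Proposition \ref{str}(c) in the $a$-direction, with \eqref{sep} and $m\lesssim h_0\nu$. This gives $\mu^{-C}L^{-1/2}(h_0\nu)^{1/2}\lesssim\mu^{-C}(\nu^2/L)^{1/4}$. The inner boxes are summed by Lemma \ref{geom} and Cauchy-Schwarz.
\end{proof}

In the cone case, take $L=\min(L_0,\mu^{-C_1}\nu^2)$ with $C_1$ large. Then $\Lambda^\nu_{L_0}-\Lambda_L^\nu=O(1)$. Lemma \ref{window} applies to $\Lambda^\nu_L$ with $\kappa\gtrsim\mu^C$ and $\delta\sim\nu/\lambda^{1/2}$. Summing over $h$, we find
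\begin{equation}\label{sharp}
|\Lambda^\nu_{L_0}|\lesssim\mu^{-1/4-\e}.
\end{equation}

To sum over $\nu$ we need a gain. We call a step wave \emph{$m$-flat} if $[u]\le1$, each $f_k$ vanishes outside a set of angles of measure $O(2^{-m})$, and $[u^\Theta]^2\lesssim2^m|\Theta|$ for every set of angles $\Theta$.

\begin{prop}\label{gain}
Let $u_j$ be $m_j$-flat for $j=1,2,3$, let $i$ be admissible, and put
\[
\g=\min\Big([u_i]_\infty,\ \min_j2^{m_j}\nu,\ \min_j(2^{m_j}\nu)^{-1}\Big).
\]
Then $|\Lambda^\nu_{L_0}|\lesssim\mu^{-C}\g^c$.
\end{prop}
\begin{proof}
Let $L_\nu=\min(L_0,c\nu)\sim\nu$. We first show that
\begin{equation}\label{low}
|\Lambda^\nu_L|\lesssim K^C\g^c\qquad\text{for }L\le L_\nu,\quad K=\mu^{-1}(1+L/\nu^2).
\end{equation}
Only cells containing an $L$-resonant triple contribute. Fix $h$. For each $(\Gamma,\Gamma')$, the slabs of these cells with $j\ne j_*$ overlap $O(K^2)$ times.

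For each $(\Gamma,\Gamma')$ we may also restrict $u_3$ to $|\eta'|\lesssim\nu$. This confines it to a set of angles of measure $O(\nu/\mu)$, and these sets overlap $O(1/\mu)$ times. So, for each $j$, the norms of the restrictions of $u_j$ to its sectors are $O(\mu^{-C})$ in $\ell^2$, and $O(\mu^{-C}\min(1,2^{m_j}\nu)^{1/6})$ in $\ell^3$.

Apply \eqref{c3} with $\vartheta\sim\min(\nu,\min_j2^{-m_j})$. Sum over the cells by Cauchy-Schwarz and over the sectors by H\"older's inequality. The contribution of the scale $h$ is at most
\begin{equation}\label{ang}
K^C(\nu/\lambda^{1/2})^c\prod_j\min\big(2^{m_j}\nu,(2^{m_j}\nu)^{-1}\big)^c .
\end{equation}

To gain a power of $[u_i]_\infty$, fix a small $\delta>0$. By \eqref{c3} and Cauchy-Schwarz, the cells with $\bb\le\delta$ contribute $O(K^C\delta^c)$. We claim that only $O((K/\delta)^C)$ contributing cells have $\bb>\delta$. Each of them contributes $O(K^C[u_i]_\infty^c)$. Optimizing $\delta$ then gives the bound $K^C[u_i]_\infty^c$ for the scale $h$. Its geometric mean with \eqref{ang} can be summed over $h$, which proves \eqref{low}.

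We prove the claim. Only $O(\delta^{-2})$ steps $f=f_{j_*,k}$ and $O(\mu^{-1}\delta^{-2})$ pairs $(\Gamma,\Gamma')$ can give rise to such cells, so we fix one of each. If $\lambda\gtrsim\lambda_*$, there are only $O(\mu^{-C})$ cells. Otherwise each box lies within $O(h)$ of a triple with $F=0$ and parameter $|\omega|\sim\mu$. Its strips are orthogonal to $(1,-3\omega^2)$ up to an angle $O(h)$.

Suppose that two cells satisfy
\begin{equation}\label{ov}
|\Omega_{j_*}\cap\Omega'_{j_*}|\ge\delta^3|\Omega| .
\end{equation}
Then their strips make an angle $O(\delta^{-3}h)$, so $|\omega^2-\omega'^2|\lesssim\delta^{-3}h$. The numbers $a_{j_*},b_{j_*},\omega$ determine the whole triple, through $a_k+a_l=-a_{j_*}$ and $a_k-a_l=\pm b_{j_*}/\omega$. Given $\Omega$, there are therefore $O((\mu\delta)^{-C})$ possibilities for the box of $\Omega'$ and for its slab $\Omega'_{j_*}$. By Lemma \ref{cell}(a) and \eqref{sep}, $\Omega$ has $O((K/\delta)^C)$ partners satisfying \eqref{ov}.

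On the other hand, take $n$ cells with $\|f\|_{L^1(\Omega_{j_*})}>\delta|\Omega|^{1/2}$, no two of which satisfy \eqref{ov}. Then
\[
n\delta\le\Big\|\sum|\Omega|^{-1/2}1_{\Omega_{j_*}}\Big\|_2\le(Cn+n^2\delta^3)^{1/2},
\]
so $n\lesssim\delta^{-2}$. Taking a maximal such family proves the claim.

Finally, let $c'$ be small. If $L=\nu^2\g^{-c'}$ is at most $L_\nu$, then \eqref{low} and Proposition \ref{decay} give the result. Otherwise $\nu^{-1}\lesssim\g^{-c'}$, so we can afford powers of $\nu^{-1}$. Moreover, in this case $\min([u_i]_\infty,\min_j2^{-m_j})\lesssim\g$. By \eqref{low} with $L=L_\nu$, and by Proposition \ref{high}(i) for each of the $O(1/\nu)$ pairs of sectors, $|\Lambda^\nu_{L_0}|\lesssim(\mu\nu)^{-C}\g^c$. This suffices.
\end{proof}

\begin{proof}[Proof of \eqref{goal2} for $d=3$]
We use the atomic decomposition of \cite[Lemma 5.1]{KeT} in the angular variable. For each step $f_k$, arrange the angles in decreasing order of $\int|f_k|^2|\eta|\,d|\eta|\,d\xi$. Then split $f_k$ according to the dyadic size $2^{-m}$ of the position in this order. This gives
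\[
u_j=\sum_{m\ge0}A_{j,m}u_{j,m},\qquad u_{j,m}\ \text{$m$-flat},\qquad\sum_mA_{j,m}^2\lesssim1,\qquad A_{j,m}[u_{j,m}]_\infty\le[u_j]_\infty .
\]
Write $\nu=2^{-m}$. Proposition \ref{gain} yields, for some $c\le1/3$,
\[
|\Lambda_{L_0}|\lesssim\mu^{-C}[u_i]_\infty^c\sum_{m,m_1,m_2,m_3}A_{i,m_i}^{-c}\prod_jA_{j,m_j}2^{-c|m_j-m|}.
\]
The sequences $(A_{j,m})_m$ and $(A_{i,m}^{1-c})_m$ are bounded in $\ell^3$. So the sum is $O(1)$ by the inequalities of Young and H\"older. This is the second bound in \eqref{goal2}, and in the compact case it implies the first.

In the cone case, take a geometric mean of Proposition \ref{gain} and \eqref{sharp}. It bounds $\Lambda^\nu_{L_0}(u_{1,m_1},u_{2,m_2},u_{3,m_3})$ by $\mu^{-1/4-\e}\prod_j2^{-\theta|m_j-m|}$, and we sum in the same way.
\end{proof}

This completes the proof of Proposition \ref{tri}, and hence of Theorems \ref{key}, \ref{main} and \ref{scat}.

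\appendix
\section{Proof of Proposition \ref{restr}}
We use the broad-narrow method of Bourgain and Guth \cite{BG}. Let $n=d+1$, and call $(1,-\nabla\psi(z))$ the normal of $\psi$ at $z$.

Our input is Tao's global form \cite[Theorem 1.7]{Tao} of the multilinear restriction theorem of Bennett, Carbery and Tao \cite{BCT}. We state it for polynomial phases of degree at most three with coefficients $O(1)$, and for data supported in $B(0,C)$. Let $A\ge2$. Suppose that the wedge product of the normals of $\psi_1,\dots,\psi_n$ has modulus at least $1/A$ on the $1/A$-neighbourhoods of the supports. Then
\begin{equation}\label{tao}
\Big\|\prod_{j=1}^n|E_{\psi_j}f_j|\Big\|_{L^r(\R^n)}\le C_rA^C\prod_{j=1}^n\|f_j\|\qquad\text{for }r>\frac2{n-1},
\end{equation}
where $C$ does not depend on $r$. For $r\le2$, randomization extends \eqref{tao} to Hilbert space valued data.

For $K\ge1$ let
\[
M_Ku(Z)=\Big(\int|u(Z+KZ')|^2\langle Z'\rangle^{-10n}dZ'\Big)^{1/2}.
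\]
This function is essentially constant on cubes of side $K$, and $|u|\lesssim K^{n/2}M_Ku$ if $u$ has bounded frequencies. If $u$ is a free wave, then $M_Ku$ is the modulus of a Hilbert space valued free wave with data of comparable norm.

\begin{lem}\label{klin}
Let $2\le k\le n$ and $q=2/(k-1)$. Let $u_1,\dots,u_k$ be free waves with data of norm at most $1$, whose normals have wedge product at least $1/A$ as above. Then $P=\prod M_Ku_j$ satisfies
\[
|\{P\ge\sigma\}|^{1/q-\e}\sigma\lesssim A^CK^{-(n-k)/2},\qquad\int_\E P^q\lesssim A^C|\E|^\e K^{-q(n-k)/2}
\]
for all $\sigma>0$ and all measurable $\E$.
\end{lem}
\begin{proof}
The second bound follows from the first. To prove the first, let $\E$ be a finite union of cubes of side $K$ on which $P\gtrsim\sigma$. After splitting the data into $O(A^C)$ pieces, we can complete the phases to a transversal $n$-tuple by linear phases $-v_i\cdot z$.

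Let $\varphi$ have bounded Fourier support, with $|\varphi|\ge1$ on the unit cube. Consider the $\ell^2$-valued wave $(\varphi((x,y)-tv_i-m))_m$, where $m$ runs over the lattice points near the projection of $\E$ along $(1,v_i)$. Its modulus is $\gtrsim1$ on $\E$, and its data have norm $O((|\E|/K)^{1/2})$. Now \eqref{tao} gives $|\E|^{(n-1)/2-\e}\sigma\lesssim A^C(|\E|/K)^{(n-k)/2}$.
\end{proof}

Split the data into $O(1)$ small balls and rescale isotropically. We may then assume that the data are supported in the unit ball, and that all second and third derivatives of the $\psi_j$ are at most a small constant $\delta$ on $B(0,2)$. The next lemma adapts the short proofs of the multilinear estimates in \cite{Gu,Be1}.

\begin{lem}\label{narrow}
Let $k\in\{2,3\}$ and $q=2/(k-1)$. Suppose that there are points $z_j^0$, $1\le j\le k$, with transversal normals and $\partial_d\psi_j(z_j^0)=0$. Suppose also that $|\partial_d^2\psi_i|+|\partial_d^3\psi_i|\gtrsim\kappa$ for one index $i\le k$. If $g_j$ has Fourier support in
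\[
\Sigma_j=\{(\tau,z):|z|\le2,\ |\tau-\psi_j(z)|+|\partial_d\psi_j(z)|\lesssim1/K\},
\]
then
\[
\int_{\R^n}\prod_{j\le k}|g_j|^q\lesssim(\kappa^{-1/4}K^{-1/5})^q\prod_{j\le k}(K^{-1/2}\|g_j\|_2)^q .
\]
\end{lem}
\begin{proof}
Write $z=(z',z_d)$. Freeze the physical variable $x_d$ dual to $z_d$, and let $m_j(x_d)$ be the $L^2$ norm of $g_j$ on the resulting copy of $\R^d$. We claim that
\begin{equation}\label{slice}
\int_{\R^d}\prod|g_j|^q\lesssim K^{1/20}\prod(K^{-1/2}m_j(x_d))^q .
\end{equation}
The $z_d$-fibres of $\Sigma_i$ have measure $O((\kappa K)^{-1/2})$, so $\|m_i\|_\infty\lesssim(\kappa K)^{-1/4}\|g_i\|_2$. Since $q(k-1)=2$, the lemma follows by integrating \eqref{slice} in $x_d$ with H\"older's inequality.

To prove \eqref{slice}, let $H_j^s=|g_j|^2*w_s$ on $\R^d$, where $w_s=s^{-d}\langle\cdot/s\rangle^{-10d}$. We show that for $1\le s\le\delta K$,
\begin{equation}\label{scale}
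\int\prod(H_j^s)^{1/(k-1)}\le C\delta^{-(d-k)/(k-1)}\int\prod(H_j^{s/\delta})^{1/(k-1)},
\end{equation}
with $C$ independent of $\delta$.

Decompose $g_j=\sum_\pi g_{j,\pi}$ smoothly, where $\pi$ runs over cubes of side $1/s$ in $z'$. Local orthogonality gives
\[
H_j^s\lesssim\sum_\pi|g_{j,\pi}|^2*w_s,\qquad\sum_\pi|g_{j,\pi}|^2*w_{s/\delta}\lesssim H_j^{s/\delta}.
\]
The frequency in the direction $\mathsf n_j=(1,-\nabla'\psi_j(z_j^0))$ is $\omega=\tau-\nabla'\psi_j(z_j^0)\cdot z'$. Let $z'_\pi$ be the centre of $\pi$, and put $\mathsf p(z_d)=\psi_j(z'_\pi,z_d)-\nabla'\psi_j(z_j^0)\cdot z'_\pi$. On the part of $\Sigma_j$ above $\pi$ we have
\[
|\omega-\mathsf p(z_d)|+|\mathsf p'(z_d)|\lesssim\delta/s .
\]
As $\mathsf p$ has degree at most three, the condition on $\mathsf p'$ defines at most two intervals. So $\omega$ lies in two intervals of length $O(\delta/s)$. Consequently $|g_{j,\pi}|^2$ is dominated, along segments of length $s/\delta$ in the direction $\mathsf n_j$, by its weighted average at that scale.

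Use linear coordinates whose first $k$ basis vectors are the $\mathsf n_j$. On a cube of side $s/\delta$ we obtain $H_j^s\lesssim\tilde H_j$, where $\tilde H_j$ is independent of the $j$th coordinate and essentially constant at scale $s$. Moreover, its mean over the cube is $O(\inf H_j^{s/\delta})$. Apply the Loomis-Whitney inequality in the first $k$ coordinates. In the other $d-k$ coordinates apply H\"older's inequality, with one factor in $L^\infty$. That factor is at most $C\delta^{-(d-k)}$ times its mean. This proves \eqref{scale}.

We iterate \eqref{scale}, starting from $|g_j|^2\lesssim H_j^1$ and ending at $s\sim K$. There H\"older's inequality gives $\int\prod(H^s_j)^{1/(k-1)}\lesssim K^{-d/(k-1)}\prod m_j^q$. For small $\delta$, the accumulated constant $C^{\log K/\log(1/\delta)}$ is at most $K^{1/20}$. This is \eqref{slice}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{restr}]
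(i) Let $u_j=E_{\psi_j}f_j$. For $J\subset\{1,2,3\}$ with $k=|J|$, put $\sigma_J=\prod_{j\in J}\sigma_j$ and $X_J=|\E|^{(k-1)/2}\sigma_J$. Lemma \ref{klin} with $K=1$ shows that the unit neighbourhood of $\E$ has measure $O(\sigma^{-C})$, and that $|\E|\sigma\lesssim\sigma^{-\e}$. We shall prove, for $k\ge2$ and $K\ge1$, that
\begin{equation}\label{rec}
X_J\lesssim\sigma^{-\e}\Big(\kappa^{-1/4}K^{-1/6}+K^C\max_{i\in J}X_{J\setminus\{i\}}^{1/2}\Big).
\end{equation}
Since $X_{\{j\}}=\sigma_j$, assertion (i) follows by using \eqref{rec} for $k=2$ and then for $k=3$. Each time we take $K$ to be a small negative power of $\max_j\sigma_j$.

Write $u_j=\sum_\pi u_{j,\pi}$, where $\pi$ runs over frequency cubes of side $1/K$. Let $\Box$ be a cube of side $K$ which meets $\E$. Call $\pi$ significant for $u_j$ if $\sup_\Box|u_{j,\pi}|\ge cK^{-d}\sigma_j$. The sum $u_j^\Box$ of the significant pieces satisfies $|u_j^\Box|\ge\sigma_j/2$ on $\E\cap\Box$.

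For each $j\in J$ pick a significant cube, with centre $z_j^0$. Let $\mathcal V$ be the span of the $k$ normals at these centres. Call $\Box$ \emph{broad} if, for some $i\in J$, the normal at the centre of a significant cube of $u_i$ has distance at least $1/K$ from $\mathcal V$. Otherwise call $\Box$ \emph{narrow}.

On a broad cube, $k+1$ pieces with transversality $\gtrsim1/K$ are significant. There are $O(K^C)$ possible choices of these pieces. Let $\E_i$ be the part of $\E$ in the broad cubes belonging to the index $i$. Lemma \ref{klin} gives $|\E_i|^{k/2}\sigma_J\sigma_i\lesssim K^C\sigma^{-\e}$. Therefore
\[
|\E_i|^{k-1}\sigma_J^2\le\big(|\E_i|^{k/2}\sigma_J\sigma_i\big)X_{J\setminus\{i\}}\lesssim K^C\sigma^{-\e}X_{J\setminus\{i\}},
\]
which accounts for the second term in \eqref{rec}.

Now let $\Box$ be narrow. If $k=2$, choose any point for the third phase as well. As $d\ge3$, there is a unit vector $w$ for which the three derivatives $\partial_w\psi_j(z_j^0)$ agree. By (K), one index in $J$ has the finite type property in the direction $w$. After a rotation and the subtraction of a common linear function, $w=e_d$ and these derivatives vanish. Narrowness then gives $|\partial_d\psi_j|\lesssim1/K$ on all significant cubes.

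Let $\varphi_\Box$ be a Schwartz function adapted to $\Box$, with $|\varphi_\Box|\ge1$ on $\Box$ and Fourier support in $B(0,1/K)$. Lemma \ref{narrow} applies to $g_j=\varphi_\Box u_j^\Box$. Let $\tilde u_j=(u_{j,\pi})_\pi$. This is a Hilbert space valued wave with data of norm at most $1$, and it does not depend on $\Box$. By orthogonality, $\|g_j\|_2\lesssim K^{n/2}M_K\tilde u_j$ on $\Box$. Hence
\[
|\E\cap\Box|\,\sigma_J^q\lesssim(\kappa^{-1/4}K^{-1/5})^qK^{qk(n-1)/2-n}\int_\Box\prod_{j\in J}(M_K\tilde u_j)^q .
\]
The union of the cubes $\Box$ has measure $O(K^n\sigma^{-C})$. We sum over the narrow ones by Lemma \ref{klin}. Since $qk(n-1)/2-n-q(n-k)/2=0$, we obtain the first term in \eqref{rec}.

(ii) By van der Corput's estimate for polynomial phases \cite[Proposition 2.1]{SW}, the $TT^*$ kernel is $O(\langle\kappa t\rangle^{-1/3})$. The usual Strichartz argument gives the $L^8$ bound.

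(iii) If $\max_j\sigma_j\ge\sigma^{1/16}$, then (ii) gives $|\E|\sigma\lesssim\kappa^{-8}\sigma^{1/2}$. Otherwise (i) gives $|\E|\sigma\lesssim\kappa^{-1}\sigma^c$. A geometric mean with the bound $|\E|\sigma\lesssim\sigma^{-\e'}$, for sufficiently small $\e'$, yields $|\E|\sigma\lesssim\kappa^{-\e}\sigma^{2\theta}$. Summing over dyadic $\sigma_1,\sigma_2,\sigma_3\lesssim1$ proves (iii).
\end{proof}

\end{document}
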